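\documentclass[12pt,british]{amsart}
\usepackage{babel}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Bas}{\mathcal{B}}
\newcommand{\Hol}{\mathcal{O}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Attracting Fatou components of polynomial automorphisms]{Attracting Fatou components of polynomial automorphisms of $\C^d$: universality and undecidability}
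\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which complex manifolds occur, up to factors $\C$ and $\C^*$, as attracting Fatou components of polynomial automorphisms of affine spaces: they are exactly the Stein manifolds with stably trivial tangent bundle. More precisely, one explicit family of polynomial automorphisms of $\C^{4m+10}$, of fixed degree and with one real parameter, realises $D\times(\C^*)^{m+2}\times\C^{2m+8}$ as an invariant non-recurrent attracting Fatou component for every pseudoconvex Runge domain $D\subseteq\C^m$. The same construction puts the Fatou components attracted to a fixed point in bijection with the solutions of any given Diophantine equation. Consequently no algorithm decides whether a polynomial automorphism, or a polynomial germ tangent to the identity, has a basin of attraction at the origin.
\end{abstract}

\maketitle
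\tableofcontents

\section*{Introduction}

The \emph{Fatou components} of a holomorphic automorphism $F$ of $\C^d$ are the connected components of the largest open set on which the iterates $F^n$, $n\in\N$, form a normal family. A Fatou component $\Omega$ is \emph{invariant} if $F(\Omega)=\Omega$, and \emph{attracting} if the iterates converge on $\Omega$ to a point of $\C^d$. An invariant attracting component is \emph{recurrent} if it contains that point, and \emph{non-recurrent} otherwise. We always place the point at the origin. By the identity principle, the union of the Fatou components attracting to the origin is the \emph{basin}
\[
\Bas(F):=\{p\in\C^d\mid F^n\to0\text{ uniformly on a neighbourhood of }p\}.
\]
We are concerned with two questions: what can the basin look like, and how can one tell whether it is non-empty?

Recurrent attracting components are copies of $\C^d$ by \cite{PVW,RR}. For polynomial automorphisms of $\C^2$, the work of M.~Lyubich and H.~Peters \cite{LP} and of T.~Ueda \cite{Ue} gives the same answer in the non-recurrent case. Components of type $\C^2\times\C^*$ in $\C^3$ were found by B.~Stens{\o}nes and L.~Vivas \cite{SV}, and components of type $\C\times(\C^*)^{d-1}$ by F.~Bracci, J.~Raissy and B.~Stens{\o}nes \cite{BRS}. J.~Reppekus \cite{Re} obtained any finite number of the latter at one fixed point. He asked whether every non-recurrent attracting invariant component is biholomorphic, or at least homotopy equivalent, to a product of copies of $\C$ and $\C^*$.

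Transcendental automorphisms can be built by successive approximation, and this is known to produce many shapes of \emph{wandering} components \cite{BT}. Polynomial automorphisms of a given degree have only finitely many parameters, and the two-dimensional theorem suggests that their invariant attracting components might form a short list. In high dimension the opposite is true. Our examples are maps of H\'enon type,
\begin{equation}\label{eq:F}
F(p,q)=\big(p+\delta(p-q)+(1-\delta)V(p),\;p\big),\qquad p,q\in\C^{d/2},
\end{equation}
where $0<\delta<1$ and $V(p)=O(\|p\|^2)$ is a polynomial map. Such a map is a polynomial automorphism with Jacobian $\delta^{d/2}$, and $dF_0$ is diagonalisable with eigenvalues $1$ and $\delta$.

We call an open set $D\subseteq\C^m$ \emph{Runge} if it is pseudoconvex and the polynomials are dense in $\Hol(D)$. Equivalently, $D$ is exhausted by polynomially convex compact sets. Our first main result is:

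\begin{thm}\label{thm:universal}
Let $m\ge1$, $d=4m+10$ and $0<\delta<1$. There is an explicit family $\{F_\beta\}_{\beta\in\R}$ of polynomial automorphisms of $\C^d$ of the form \eqref{eq:F}, of degree $10m+30$ and affine in $\beta$, with the following property. For every Runge open set $D\subseteq\C^m$ there is a dense set of $\beta\in\R$ for which
\begin{enumerate}
\item $\Bas(F_\beta)$ is biholomorphic to $D\times(\C^*)^{m+2}\times\C^{2m+8}$,
\item each connected component of $\Bas(F_\beta)$ is an invariant non-recurrent attracting Fatou component.
\end{enumerate}
\end{thm}

This settles the first question up to factors $\C$ and $\C^*$:

\begin{cor}\label{cor:class}
For a connected complex manifold $X$ the following are equivalent:
\begin{enumerate}
\item For some $a,b\in\N$, the product $X\times\C^a\times(\C^*)^b$ is biholomorphic to an invariant non-recurrent attracting Fatou component of a polynomial automorphism of some $\C^d$.
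\item For some $a,b\in\N$, this product is biholomorphic to an attracting Fatou component of a holomorphic automorphism of some $\C^d$.
\item $X$ is Stein and its holomorphic tangent bundle is stably trivial.
\end{enumerate}
\end{cor}

The corollary applies to every domain of holomorphy and to every open Riemann surface. Thus an invariant attracting component of a polynomial automorphism may carry non-constant bounded holomorphic functions, and its fundamental group may be non-abelian and infinitely generated. In particular, both forms of the question in \cite{Re} have a negative answer already for polynomial maps.

\begin{rem}\label{rem:kob}
Some stabilisation is necessary, because an attracting Fatou component of a polynomial automorphism is never Kobayashi hyperbolic. We do not know whether the factors $\C^*$ can be avoided, and we have not tried to minimise the dimension.
\end{rem}

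For the second question there are many sufficient conditions, formulated in terms of characteristic directions, indices or resonances; see for instance \cite{Ha94,Ha98,Vi,BZ,BRZ,ABT}. Our second main result shows that they cannot be completed to an effective criterion.

\begin{thm}\label{thm:dioph}
From a polynomial $P\in\Z[t_1,\ldots,t_k]$ one can compute a polynomial automorphism of $\C^{14k+28}$ of the form \eqref{eq:F}, with coefficients in $\Q(i)$, whose Fatou components attracting to the origin are in bijection with the solutions of $P=0$ in positive integers. Each of these components is invariant, non-recurrent and biholomorphic to $\mathbb{D}^{k+1}\times\C^*\times\C^{13k+26}$.
\end{thm}

\begin{cor}\label{cor:undec}
There is an integer $\Delta$ such that, for maps $F$ of degree at most $\Delta$ with coefficients in $\Q(i)$ and $F(0)=0$, no algorithm decides whether $\Bas(F)\neq\emptyset$ in either of the following classes:
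\begin{enumerate}
\item polynomial automorphisms of $\C^{154}$,
\item polynomial self-maps of $\C^{77}$ tangent to the identity at the origin.
\end{enumerate}
\end{cor}

Arnold's problem on the stability of equilibria of real polynomial vector fields has recently been shown to be undecidable \cite{Ko,SLL}. The problem here is of a different kind: we ask for the existence of some attracted open set, and so must exclude all attraction coming from complex initial values that do not encode integers. The use of the sine function to single out the integers goes back to D.~Richardson \cite{Ri}.

In Theorem~\ref{thm:universal} the set $D$ is stored in the arithmetic of the number $\beta$. This rests on a statement about small divisors that involves no dynamics. Let $r=m+2$ and $\omega_j=2^{j/r}$ for $1\le j\le r$. For $x\in\C^m$ put $x^{m+1}:=1$ and $x^{m+2}:=i$, and with the Bessel function $J_0$ define the entire functions
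\begin{equation}\label{eq:Mbeta}
M_\beta(x,\tau):=\int_0^\tau\Big(1-\frac s\tau\Big)e^{i\beta s}\prod_{j=1}^rJ_0\Big(4\sqrt{x^j}\,\sin\frac{\omega_js}2\Big)\,ds .
\end{equation}

\begin{thm}\label{thm:divisors}
For every Runge open set $D\subseteq\C^m$ there is a dense set of real numbers $\beta\notin\Z\omega_1+\cdots+\Z\omega_r$ such that:
\begin{enumerate}
\item If $K\subseteq D$ is compact, then $\Re M_\beta(\cdot,\tau)<-1$ on $K$ for all large $\tau$.
\item If $U\subseteq\C^m$ is open and not contained in $D$, then $\sup_U\Re M_\beta(\cdot,\tau)>1$ for arbitrarily large $\tau$.
\end{enumerate}
\end{thm}

The selection of $\beta$ by ever closer resonances is in the spirit of D.~Anosov and A.~Katok \cite{AK}. That a real parameter in an algebraic differential equation can store an arbitrary function of time is known from the universal equations of M.~Boshernitzan \cite{Bo} and of O.~Bournez and A.~Pouly \cite{BP}. Those results concern particular real solutions, whereas a Fatou component requires the same outcome for an open set of complex initial values. We achieve this by averaging over the tori contained in a basin of the type introduced in \cite{BZ,BRS,Re}.

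\subsection*{Outline}

In Section~\ref{sec:local} we define a class of skew products of the form \eqref{eq:F} and determine the basin of their common base map. In Section~\ref{sec:orbits} we integrate the fibre equations asymptotically and describe the whole basin in terms of means such as \eqref{eq:Mbeta}. Section~\ref{sec:divisors} contains the proof of Theorem~\ref{thm:divisors}. We deduce Theorem~\ref{thm:universal}, Corollary~\ref{cor:class} and Remark~\ref{rem:kob} in Section~\ref{sec:geometry}, and we prove Theorem~\ref{thm:dioph} and Corollary~\ref{cor:undec} in Section~\ref{sec:number}.

\subsection*{Conventions}

We write $\N=\{0,1,\ldots\}$ and $\mathbb D$ for the unit disc. Components of vectors carry upper indices, and a lower index $n$ marks the value of a quantity at time $n$ along an orbit. In particular, orbits of \eqref{eq:F} are written $F^n(p_0,p_{-1})=(p_n,p_{n-1})$. For $\alpha\in\Z^r$ we set $|\alpha|=|\alpha_1|+\cdots+|\alpha_r|$ and use multi-index notation. The space $\Hol(\C^m)$ has the topology of locally uniform convergence.

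\numberwithin{thm}{section}
\numberwithin{equation}{section}

\section{Local basins of attraction}\label{sec:local}

We first introduce the maps and a lemma on the linear recurrences satisfied by their coordinates. We then construct a local basin for the only non-linear part of the system and determine the corresponding global basin.

\subsection{The maps}\label{subsec:maps}

The construction depends on the following data:
\begin{itemize}
\item numbers $0<\delta<1$ and $\beta\in\R$;
\item a vector $\omega\in\R^r$, $r\ge1$, such that for some $c>0$
\begin{equation}\label{eq:dioph}
|\alpha\cdot\omega|\ge c|\alpha|^{-r}\quad\text{for all }\alpha\in\Z^r\setminus\{0\};
\end{equation}
\item functions $A^1(x,\theta),\ldots,A^{m_1}(x,\theta)$ that are polynomials in $x\in\C^m$ and Laurent polynomials in $\theta\in(\C^*)^r$;
\item polynomials $H^1(x,R),\ldots,H^{m_2}(x,R)$ that are affine in $R\in\C^{m_1}$.
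\end{itemize}
Define $\nu_0,\ldots,\nu_r\in\R$ by $\nu_j-\nu_0=\omega_j$ and $\nu_0+\cdots+\nu_r=0$, and let $\partial:=\sum_ji\omega_j\theta^j\,\partial/\partial\theta^j$. We use the coordinates
\[
p=(z,\xi,y,v)\in\C^{r+1}\times\C^m\times\C^{m_1}\times\C^{m_2},\qquad z=(z^0,\ldots,z^r),
\]
and the rational functions
\[
u:=z^0\cdots z^r,\qquad\theta^j:=z^j/z^0,\qquad x:=\xi/z^0,\qquad R:=y/u^2 .
\]
For an integer $N$ put $a^j(u):=i\nu_ju^{N-1}-u^N/(r+1)$, and let $V$ have the components
\begin{equation}\label{eq:V}
\begin{aligned}
V_{z^j}&=a^j(u)z^j,&\qquad V_{y^l}&=u^{N-1}\big((i\beta+\partial A^l(x,\theta)-2u)y^l+u^2\big),\\
V_{\xi^j}&=a^0(u)\xi^j,& V_{v^k}&=u^{N-1}H^k(x,R)\,v^k .
\end{aligned}
\end{equation}
All denominators divide a power of $u$. We fix an \emph{odd} $N\ge9$ so large that $V$ is a polynomial map divisible by $u$. Then \eqref{eq:F} defines a polynomial automorphism $F$ of $\C^d$, where $d=2(r+1+m+m_1+m_2)$. It is a skew product over the automorphism $F_{\rm b}$ of $\C^{2r+2}$ that acts on the variables $(z_0,z_{-1})$.

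The idea is that attracted orbits follow the vector field $V$. In the time $\tau=1/u$, the flow of $V$ keeps $x$ constant, rotates $\theta$ with frequency vector $\omega$, and satisfies $dR^l/d\tau=(i\beta+\partial A^l)R^l+1$ and $dv^k/d\tau=H^kv^k$. The $n$-th iterate will correspond to the time
\[
\tau_n:=(Nn)^{1/N},\qquad\text{with}\quad\tau_{n+1}-\tau_n=\tau_n^{1-N}+O(\tau_n^{1-2N}).
\]
We will repeatedly use that $\sum_{k\ge n}\tau_k^{-N-\lambda}=O(\tau_n^{-\lambda})$ and $\sum_{k=1}^n\tau_k^{-N+\lambda}=O(\tau_n^\lambda)$ for $\lambda>0$.

\subsection{Linear recurrences}

Along an orbit of $F$, each coordinate satisfies a recurrence
\begin{equation}\label{eq:rec}
y_{n+1}=y_n+\delta(y_n-y_{n-1})+(1-\delta)(a_ny_n+b_n).
\end{equation}
A solution is determined by any two consecutive values. Fix $\delta_1\in(\delta,1)$.

\begin{lem}\label{lem:rec}
Assume $a_n\to0$.
\begin{enumerate}
\item The homogeneous equation \textup($b_n\equiv0$\textup) has a solution $E$ with $E_n\ne0$ for all $n$ from some $n_0$ on and $E_{n+1}/E_n\to1$. There is a linear form $\ell$ on its space of solutions such that $y_n/E_n=\ell(y)+O(\delta_1^n)$.
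\item If $a_n=O(\tau_n^{2-N})$, then $E_n=c\exp\big(\sum_{k<n}a_k\big)(1+O(\tau_n^{4-N}))$ with $c\neq0$.
\item If moreover $b_n/E_n=O(\tau_n^{2-N})$, then every solution of \eqref{eq:rec} satisfies
\[
y_n/E_n=c'+\sum_{k=n_0}^{n-1}b_k/E_k+O(\tau_n^{4-N})\quad\text{for some }c'\in\C .
\]
\end{enumerate}
If $a_n$ and $b_n$ depend holomorphically on a parameter and the hypotheses hold uniformly, then $E,\ell,c,c'$ can be taken holomorphic, and the estimates are locally uniform in the parameter and the initial values.
\end{lem}

\begin{proof}
Take $n_0$ such that $|a_n|$ is small for $n\ge n_0$, and let $E_{n_0-1}=E_{n_0}=1$. The ratios $\rho_n=E_n/E_{n-1}$ satisfy
\begin{equation}\label{eq:ricc}
\rho_{n+1}-1=\delta(\rho_n-1)/\rho_n+(1-\delta)a_n ,
\end{equation}
so they stay close to $1$ and tend to $1$. For a solution $y$ of \eqref{eq:rec}, the differences $D_n=y_n/E_n-y_{n-1}/E_{n-1}$ satisfy
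\begin{equation}\label{eq:diff}
D_{n+1}=\frac{\delta D_n}{\rho_n\rho_{n+1}}+(1-\delta)\frac{b_n}{E_{n+1}} .
\end{equation}
For $b_n\equiv0$ this gives $D_n=O(\delta_1^n)$ and hence Part~(1).

Let $(Y_n,f_n)$ be $(\log\rho_n,a_n)$ in Part~(2) and $(D_n,b_n/E_n)$ in Part~(3). Equations \eqref{eq:ricc} and \eqref{eq:diff} show first that $Y_n=O(\tau_n^{2-N})$, and then that
\[
Y_{n+1}=\delta Y_n+(1-\delta)f_n+O(\tau_n^{4-2N}).
\]
Summation yields $\sum_{k=n_0+1}^nY_k=\sum_{k=n_0}^{n-1}f_k+\text{const}+O(\tau_n^{4-N})$, which proves both parts. With parameters, $n_0$ can be chosen uniformly and all series converge locally uniformly.
\end{proof}

\subsection{The basin of the base map}

As for the one-resonant germs of \cite{BZ,BRS,Re}, the product $u$ behaves like a parabolic variable and the torus preserving $u$ gives the topology of the basin. The remaining directions are treated like those of the semi-attracting germs in \cite{Ue,Ha94}.

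\begin{prop}\label{prop:base}
The basin $B:=\Bas(F_{\rm b})$ is biholomorphic to $(\C^*)^r\times\C^{r+2}$. There are holomorphic functions $c^0,\ldots,c^r:B\to\C^*$ such that, locally uniformly on $B$,
\begin{align}
u_n&=\tau_n^{-1}(1+O(\tau_n^{2-N})),\label{eq:un}\\
z_n^j&=c^j\tau_n^{-1/(r+1)}e^{i\nu_j\tau_n}(1+O(\tau_n^{4-N})).\label{eq:zn}
\end{align}
In particular $0\in\partial B$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction.} The group $\mathbb T=\{s\in(\C^*)^{r+1}\mid s^0\cdots s^r=1\}$ acts by multiplying the pair $(z_0^j,z_{-1}^j)$ by $s^j$, and it commutes with $F_{\rm b}$. The action is free and proper on the completely invariant set $(\C^2\setminus\{0\})^{r+1}$. So $F_{\rm b}$ induces an automorphism $G$ of the quotient manifold $Y$. Where no coordinate vanishes, $u$ and the ratios $\rho^j=z_0^j/z_{-1}^j$ are coordinates on $Y$, in which $G$ reads
\[
\rho_1^j=1+\delta(\rho^j-1)/\rho^j+(1-\delta)a^j(u),\qquad u_1=u\rho_1^0\cdots\rho_1^r .
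\]
These expressions are holomorphic near $u=0$, $\rho=(1,\ldots,1)$.

For $\chi^j=1+a^j$, the defect $\rho_1-\chi(u_1)$ along the curve $\rho=\chi(u)$ is $O(u^{2N-2})$. Adding $cu^k$ to $\chi$, with $c\in\C^{r+1}$ and $k\ge2N-2$, changes the defect by $(\delta-1)cu^k+O(u^{k+1})$. Hence there are polynomials $\chi^j=1+a^j+O(u^{2N-2})$ whose defect is $O(u^{3N})$. With $\sigma:=\rho-\chi(u)$ and $\sum_ja^j=-u^N$, we obtain
\begin{equation}\label{eq:G}
\begin{aligned}
u_1&=g(u)+O(|u|\|\sigma\|),\qquad g(u)=u(1-u^N+O(u^{2N-2})),\\
\sigma_1&=\delta\sigma+O\big(\|\sigma\|(\|\sigma\|+|u|)\big)+O(|u|^{3N}).
\end{aligned}
\end{equation}

\emph{Step 2: a local basin.} By the Leau--Fatou theorem there is a univalent function $\Psi$ on a right half-plane with $g(\Psi(t))=\Psi(t+1)$ and $\Psi(t)\sim(Nt)^{-1/N}$ as $t\to\infty$. We write $u=\Psi(t)$ and
\[
S(T,\gamma):=\{t\in\C\mid\Re t>T,\ |\arg t|<\gamma\}.
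\]
Choose $\varepsilon>0$ small and then $T$ large. By \eqref{eq:G} and Cauchy's estimate for $\Psi^{-1}$, we have $t_1=t+1+O(|t|\|\sigma\|)$ for $t\in S(T/2,\pi/3)$ and small $\sigma$. For $t\in S(T,\pi/4)$ and $\|\sigma\|<2\varepsilon$, induction now gives
\begin{equation}\label{eq:ind}
\|\sigma_n\|\le2\varepsilon\delta_1^n+C|t+n|^{-3},\qquad|t_n-t-n|\le C\varepsilon|t| ,
\end{equation}
with $C$ independent of $\varepsilon$ and $T$. Indeed, the second bound keeps $t_n$ in $S(T/2,\pi/3)$ and $|t_n|$ comparable to $|t+n|$, so \eqref{eq:G} propagates the first. The first bound gives $\sum_n|t_n|\|\sigma_n\|=O(\varepsilon|t|+1/T)$, which propagates the second.

Therefore $\varphi:=\lim_n(t_n-n)$ is holomorphic, with $\varphi\circ G=\varphi+1$ and $|\varphi-t|\le C\varepsilon|t|$. By Cauchy's estimate, $\partial\varphi/\partial t$ is close to $1$ on the convex set $S(2T,\pi/5)$. So for each $\sigma$ the function $\varphi(\cdot,\sigma)$ is injective there, and by Rouch\'e's theorem its image contains $S:=S(3T,\pi/6)$. We may thus use $(\varphi,\sigma)\in S\times\{\|\sigma\|<2\varepsilon\}$ as coordinates on an open subset of $Y$. In them
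\[
G(\varphi,\sigma)=(\varphi+1,G_\varphi(\sigma)),\qquad G_\varphi(\sigma)=\delta\sigma+O(\varepsilon^2).
\]
The set $\Pi:=S\times\{\|\sigma\|<\varepsilon\}$ is mapped into itself. On it $\|dG_\varphi-\delta\id\|\le\eta$ with $\eta=O(\varepsilon)$, and we may assume
\begin{equation}\label{eq:bunch}
(\delta+\eta)^2<\delta-\eta .
\end{equation}

Let $Y_0:=\bigcup_nG^{-n}(\Pi)$, and let $B'$ be its preimage in $\C^{2r+2}$. By \eqref{eq:G} and \eqref{eq:ind}, we have $u_{n+1}^{-N}=u_n^{-N}+N+O(\tau_n^{2-N})$ locally uniformly on $B'$. Hence $u_n^{-N}=Nn+O(\tau_n^2)$, which is \eqref{eq:un}. It follows that
\[
\sum_{k<n}a^j(u_k)=i\nu_j\tau_n-\frac{\log\tau_n}{r+1}+\text{const}+O(\tau_n^{3-N}).
\]
The sequence $z^j$ solves the homogeneous equation \eqref{eq:rec} with $a_n=a^j(u_n)$, and $\ell(z^j)\ne0$ because $z^j_{n+1}/z^j_n\to1$. So Lemma~\ref{lem:rec} gives \eqref{eq:zn} on $B'$. In particular $B'\subseteq B$.

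\emph{Step 3: the type of $B'$.} The functional equation extends $\varphi$ to a surjection $Y_0\to\C$. We linearise along its fibres as in \cite{RR}. Fix $k\in\N$. For $\varphi\in S-k$ and $n\ge k$, let $\sigma_n^*=O(\varepsilon^2)$ and $\Lambda_n$ be the value and the derivative at $0$ of $G_{\varphi+n-1}\circ\cdots\circ G_{\varphi+k}$. Over $S-k$ we define
\[
\psi_k:=\lim_{n\to\infty}\Lambda_n^{-1}(\sigma_n-\sigma_n^*).
\]
Since $\sigma_n-\sigma_n^*=O((\delta+\eta)^n)$, consecutive terms differ by $O((\delta+\eta)^{2n}(\delta-\eta)^{-n})$. By \eqref{eq:bunch} the limit is locally uniform. The same estimate, started at time $n$, shows that
\[
\Lambda_n\psi_k=\sigma_n-\sigma_n^*+O(\|\sigma_n-\sigma_n^*\|^2)\quad\text{on }G^{-n}(\Pi),
\]
with a constant independent of $n$. As a function of $\sigma_n$, the left-hand side is therefore injective on a ball of fixed radius around $\sigma_n^*$ and covers a ball of fixed radius around $0$. Every orbit starting in the fibre eventually lies in the first ball, and $\Lambda_n\to0$. Hence $\psi_k$ maps each fibre bijectively onto $\C^{r+1}$.

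Let $\Lambda_n'$ belong to another index $k'$. The two reference orbits are at distance $O((\delta+\eta)^n)$. Hence $\Lambda_n^{-1}\Lambda_n'$ again has increments $O((\delta+\eta)^{2n}(\delta-\eta)^{-n})$ and converges, so $\psi_k$ is an affine function of $\psi_{k'}$ on each fibre. Thus $Y_0$ is a holomorphic affine bundle over $\C$, and $Y_0\cong\C^{r+2}$. Since line bundles on $\C^{r+2}$ are trivial, the principal $\mathbb T$-bundle $B'$ is biholomorphic to $(\C^*)^r\times\C^{r+2}$.

\emph{Step 4: $B\subseteq B'$.} Along the orbit of a point of $B$ we have $a^j(u_n)\to0$, so Lemma~\ref{lem:rec}(1) applies to each $z^j$.

Suppose $\ell(z^j)=0$ for some $j$. Then $u_n$ decays exponentially, and the derivatives of $F_{\rm b}$ along the orbit differ from $L:=(dF_{\rm b})_0$ by a summable sequence. The powers of $L$ are bounded and have norm at least $1$. So at a sufficiently late point of the orbit, $dF_{\rm b}^n$ stays within $1/2$ of $L^n$ for all $n$ and does not tend to $0$. This contradicts uniform convergence near that point.

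Hence $\rho_n^j\to1$ for all $j$, so that $\sigma_n\to0$ and $u_{n+1}/u_n\to1$. Now \eqref{eq:G} gives $\sigma_n=O(|u_n|^{3N})$, and then $u_{n+1}^{-N}-u_n^{-N}\to N$. As $u_{n+1}/u_n\to1$, the sequence $\tau_nu_n$ converges to an $N$-th root of unity $\zeta$. Lemma~\ref{lem:rec}(2) yields
\[
\log|z_n^j|=\big(\Re(i\nu_j\zeta^{-1})+o(1)\big)\tau_n .
\]
The $\nu_j$ take both signs and $z_n\to0$, so $\zeta$ is real. Since $N$ is odd, $\zeta=1$. Thus $u_n=\Psi(t_n)$ with $t_n\sim n$, and the orbit enters $\Pi$.
\end{proof}

\section{Classification of attracted orbits}\label{sec:orbits}

In this section we decide which points over $B$ belong to $\Bas(F)$. We keep the setting of Section~\ref{subsec:maps} and assume throughout that
\begin{equation}\label{eq:nonres}
\varepsilon_\alpha:=\beta+\alpha\cdot\omega\ne0\quad\text{for all }\alpha\in\Z^r .
\end{equation}
Let $\widetilde B\subseteq\C^d$ be the set of points whose base point lies in $B$. It is invariant, contains $\Bas(F)$, and does not contain the origin.

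\subsection{First integrals}

\begin{lem}\label{lem:integral}
There is a holomorphic map $X:\widetilde B\to\C^m$ with $X\circ F=X$ and $x_n=X+O(\delta_1^n)$ locally uniformly. It is the first component of a biholomorphism
\[
\widetilde B\to\C^m\times(\C^*)^r\times\C^{d-m-r}.
\]
\end{lem}

\begin{proof}
The sequences $\xi^j$ and $z^0$ solve the same homogeneous recurrence. By Lemma~\ref{lem:rec}(1), their ratio converges at the stated rate to $X^j=\ell(\xi^j)/\ell(z^0)$. For a fixed base point, $X^j$ is a linear form in $(\xi_0^j,\xi_{-1}^j)$ with value $1$ at the non-zero vector $(z_0^0,z_{-1}^0)$. The form $\xi_0^jz_{-1}^0-\xi_{-1}^jz_0^0$ is non-zero and vanishes at this vector. So the two forms can replace $(\xi_0^j,\xi_{-1}^j)$ as coordinates, and Proposition~\ref{prop:base} completes the proof.
\end{proof}

\subsection{Averaging}

Let $A$ be one of the functions $A^l$, and expand
\[
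e^{A(x,\theta)}=\sum_{\alpha\in\Z^r}c_\alpha(x)\theta^\alpha,\qquad e^{-A(x,\theta)}=\sum_{\alpha\in\Z^r}\tilde c_\alpha(x)\theta^{-\alpha},\qquad w_\alpha:=c_\alpha\tilde c_\alpha .
\]
The series converge on all of $(\C^*)^r$. Hence the coefficients decay faster than any exponential in $|\alpha|$, locally uniformly in $x$.

\begin{defn}\label{def:mean}
The \emph{mean} associated with $A$ is
\[
M(x,\tau):=\sum_\alpha w_\alpha(x)\kappa(\varepsilon_\alpha,\tau),\qquad\text{where}\quad\kappa(\varepsilon,\tau):=\int_0^\tau\Big(1-\frac s\tau\Big)e^{i\varepsilon s}\,ds .
\]
\end{defn}

For real $\varepsilon\neq0$, integration by parts gives
\begin{equation}\label{eq:kappa}
\kappa(\varepsilon,\tau)=\frac i\varepsilon+\frac1{i\varepsilon\tau}\int_0^\tau e^{i\varepsilon s}\,ds,\qquad|\kappa(\varepsilon,\tau)|\le\min\Big\{\frac\tau2,\frac2{|\varepsilon|}\Big\}.
\end{equation}
With $\kappa(\varepsilon,0):=0$ and $\kappa(\varepsilon,\infty):=i/\varepsilon$, the function $\kappa$ is continuous on $(\R\setminus\{0\})\times[0,\infty]$.

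The point of the next lemma is that $M$ depends on neither of the initial values $\theta^*$ and $C$.

\begin{lem}\label{lem:average}
For $x\in\C^m$, $\theta^*\in(\C^*)^r$ and $C\in\C$, let $\theta(\tau):=(\theta^{*j}e^{i\omega_j\tau})_{j}$ and
\begin{equation}\label{eq:R}
\Gamma(\tau):=e^{i\beta\tau+A(x,\theta(\tau))},\qquad R(\tau):=\Gamma(\tau)\Big(C+\int_0^\tau\frac{ds}{\Gamma(s)}\Big).
\end{equation}
Then $\frac1\tau\int_0^\tau R(t)\,dt=M(x,\tau)+o(1)$ as $\tau\to\infty$, locally uniformly in $(x,\theta^*,C)$.
\end{lem}

\begin{proof}
We have $\Gamma(\tau)=\sum c_\alpha(\theta^*)^\alpha e^{i\varepsilon_\alpha\tau}$. By \eqref{eq:nonres} and dominated convergence, $\int_0^\tau\Gamma=o(\tau)$. The remaining part of $\int_0^\tau R$ equals
\[
\sum_{\alpha,\alpha'}c_\alpha\tilde c_{\alpha'}(\theta^*)^{\alpha-\alpha'}I(\varepsilon_\alpha,\varepsilon_{\alpha'}),\qquad I(a,b):=\int_0^\tau e^{iat}\int_0^te^{-ibs}\,ds\,dt .
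\]
Since $I(a,a)=\tau\kappa(a,\tau)$, the diagonal contributes $\tau M(x,\tau)$. For $a\neq b$,
\[
I(a,b)=\frac1{i(a-b)}\Big(e^{i(a-b)\tau}\int_0^\tau e^{ibs}\,ds-\int_0^\tau e^{ias}\,ds\Big).
\]
So each off-diagonal integral is bounded in $\tau$ by \eqref{eq:nonres}. By \eqref{eq:dioph} it is also $O(\tau|\alpha-\alpha'|^r)$, uniformly in $\alpha$ and $\alpha'$. Dominated convergence shows that the off-diagonal sum is $o(\tau)$.
\end{proof}

We will use only one basic example. For $r=1$ and $A=\theta-x/\theta$ with $x\in\C$, write $W_n$ in place of $w_n$. Multiplying out the exponential series gives, for $n\ge0$,
\begin{equation}\label{eq:W}
W_{\pm n}(x)=x^n\Big(\sum_{k\ge0}\frac{(-x)^k}{k!\,(n+k)!}\Big)^2=\frac{x^n}{(n!)^2}(1+o(1))\quad\text{as }n\to\infty .
\end{equation}
The sum $\sum_nW_ne^{ins}$ is the constant term in $\theta$ of $\exp(A(x,e^{is}\theta)-A(x,\theta))$. Hence
\begin{equation}\label{eq:gen}
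\sum_{n\in\Z}W_n(x)e^{ins}=\sum_{k\ge0}\frac{(-4x\sin^2(s/2))^k}{(k!)^2}=J_0\big(4\sqrt x\sin(s/2)\big).
\end{equation}

\subsection{Description of the basin}

Let $M=(M^1,\ldots,M^{m_1})$ be the vector of means associated with $A^1,\ldots,A^{m_1}$, and put
\[
L(x,\tau):=\max_{1\le k\le m_2}\Re H^k(x,M(x,\tau)).
\]

\begin{prop}\label{prop:basin}
Let $D\subseteq\C^m$ be an open set such that
\begin{enumerate}
\item[(a)] $\limsup_{\tau\to\infty}\sup_KL(\cdot,\tau)<0$ for every compact $K\subseteq D$,
\item[(b)] $\limsup_{\tau\to\infty}\sup_UL(\cdot,\tau)>0$ for every open $U\not\subseteq D$.
\end{enumerate}
Then $\Bas(F)=X^{-1}(D)\cong D\times(\C^*)^r\times\C^{d-m-r}$. Each connected component of $\Bas(F)$ is an invariant non-recurrent attracting Fatou component.
\end{prop}

\begin{proof}
All estimates below are locally uniform on $\widetilde B$. By \eqref{eq:zn} and Lemma~\ref{lem:integral} we have $z_n\to0$ and $\xi_n\to0$. Moreover $\theta_n=\theta(\tau_n)+O(\tau_n^{4-N})$, where $\theta(\tau)$ is as in Lemma~\ref{lem:average} with $\theta^{*j}=c^j/c^0$.

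Consider a coordinate $y=y^l$, and let $\Gamma$ be given by \eqref{eq:R} with $A=A^l$ and $x=X$. The function $\Gamma$, its reciprocal and its derivatives are bounded. The sequence $y_n$ solves \eqref{eq:rec} with $b_n=u_n^{N+1}$ and
\[
a_n=\Big(\frac{\Gamma'(\tau_n)}{\Gamma(\tau_n)}-\frac2{\tau_n}\Big)\tau_n^{1-N}+O(\tau_n^{5-2N})
=\int_{\tau_n}^{\tau_{n+1}}\Big(\frac{\Gamma'}{\Gamma}-\frac2\tau\Big)d\tau+O(\tau_n^{5-2N}).
\]
Lemma~\ref{lem:rec}(2) gives $E_n=c\,\tau_n^{-2}\Gamma(\tau_n)(1+O(\tau_n^{5-N}))$ with $c\ne0$, and therefore
\[
\frac{b_n}{E_n}=\frac1c\int_{\tau_n}^{\tau_{n+1}}\frac{d\tau}{\Gamma(\tau)}+O(\tau_n^{6-2N}).
\]
By Lemma~\ref{lem:rec}(3) it follows that
\[
R_n^l=y_n^l/u_n^2=R^l(\tau_n)+O(\tau_n^{6-N}),
\]
where $R^l(\tau)$ has the form \eqref{eq:R} with a locally bounded constant $C$. Both $R^l$ and its derivative are $O(\tau)$. In particular $y_n=O(\tau_n^{-1})\to0$.

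Next, $v^k$ solves the homogeneous recurrence with
\[
a_n=u_n^{N-1}H^k(x_n,R_n)=\int_{\tau_n}^{\tau_{n+1}}H^k(X,R(\tau))\,d\tau+O(\tau_n^{7-2N}).
\]
Here $a_n=O(\tau_n^{2-N})$, and the errors are summable because $N\ge9$. Let $E^k$ be the solution provided by Lemma~\ref{lem:rec}. Since $H^k$ is affine in $R$, Lemmas~\ref{lem:rec}(2) and~\ref{lem:average} give
\begin{equation}\label{eq:growth}
\max_k\log|E_n^k|=\tau\big(L(X,\tau)+o(1)\big)\quad\text{for }\tau_n\le\tau\le\tau_{n+1},\ n\to\infty .
\end{equation}
As $v_n^k=O(|E_n^k|)$, Condition~(a) implies $X^{-1}(D)\subseteq\Bas(F)$.

Conversely, take a point of $\Bas(F)$ and a small neighbourhood $U_1\times U_2$ of it, with $U_1$ in the variables $z,\xi,y$ and $U_2$ in the variables $v$. We may assume that the convergence $F^n\to0$ and the estimates above are uniform there. By linearity, $v_n\to0$ uniformly over $U_1$ for any bounded set of initial values $(v_0,v_{-1})$. So $E_n^k\to0$ uniformly on $U_1$, and \eqref{eq:growth} gives $\limsup_\tau\sup_UL(\cdot,\tau)\le0$ for the open set $U=X(U_1\times U_2)$. Condition~(b) forces $U\subseteq D$.

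Thus $\Bas(F)=X^{-1}(D)$, and its type is given by Lemma~\ref{lem:integral}. Its components are the preimages of the components of $D$. They are invariant because $X\circ F=X$, and they do not contain the origin.
\end{proof}

\section{Small divisors}\label{sec:divisors}

In this section we prove Theorem~\ref{thm:divisors}. We show that one near-resonance adds a prescribed function to the limit of $M_\beta$ while leaving the early values almost unchanged, and we then use infinitely many resonances to steer $M_\beta$ through a sequence of convex sets.

Let $r=m+2$ and $\omega_j=2^{j/r}$. These numbers are algebraic integers forming a basis of $\Q(2^{1/r})$. So the norm of $\alpha\cdot\omega$ is a non-zero integer for $\alpha\ne0$, which gives \eqref{eq:dioph}. By \eqref{eq:gen}, the function \eqref{eq:Mbeta} is
\begin{equation}\label{eq:series}
M_\beta(\tau):=M_\beta(\cdot,\tau)=\sum_{\alpha\in\Z^r}w_\alpha\,\kappa(\beta+\alpha\cdot\omega,\tau),\qquad w_{(\mu,p,q)}=W_p(1)W_q(i)\,W_\mu ,
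\end{equation}
where $W_\mu(x):=W_{\mu_1}(x^1)\cdots W_{\mu_m}(x^m)$ for $\mu\in\Z^m$. It is continuous in $(\beta,\tau)\in\R\times[0,\infty)$ with values in $\Hol(\C^m)$.

We call $\beta$ \emph{good} if $|\beta+\alpha\cdot\omega|\ge c(1+|\alpha|)^{-r-1}$ for some $c>0$ and all $\alpha\in\Z^r$. Almost every $\beta$ is good. For good $\beta$, the series \eqref{eq:series} defines a continuous path on the compact interval $[0,\infty]$, by \eqref{eq:kappa}. A \emph{generator} is a function $tW_\mu$ with $\mu\in\N^m$ and $t\in(\R\cup i\R)\setminus\{0\}$.

\begin{lem}\label{lem:dense}
Finite sums of generators are dense in $\Hol(\C^m)$.
\end{lem}

\begin{proof}
These sums form the complex span of the $W_\mu$, and by taking products it suffices to treat $m=1$. By \eqref{eq:gen}, the closed span contains $\sum_k(-\lambda x)^k/(k!)^2$ for all $\lambda\in[0,4]$. Differentiating with respect to $\lambda$ at $0$ yields every monomial.
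\end{proof}

\begin{lem}\label{lem:step}
Let $\beta$ be good and let $g$ be a generator. There are good numbers $\beta_q$ and functions $\zeta_q:[0,\infty]\to\{|\zeta|\le2\}$, indexed by an infinite set of $q\in\N$, such that as $q\to\infty$:
\begin{enumerate}
\item $\beta_q\to\beta$,
\item $\zeta_q(\infty)=1$, and $\zeta_q\to0$ uniformly on bounded intervals,
\item $M_{\beta_q}(\tau)-M_\beta(\tau)-\zeta_q(\tau)g\to0$ in $\Hol(\C^m)$, uniformly in $\tau\in[0,\infty]$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $g=tW_\mu$, and restrict $q$ to the parity for which $i^{q+1}/t$ is real. For $\vartheta$ irrational and $\gamma$ real, there are arbitrarily large $n\in\N$ such that $n\vartheta-\gamma$ is within $3/n$ of an integer \cite[Theorem~440]{HW}. Apply this with $\vartheta=2\omega_r/\omega_{r-1}$. We find infinitely many $q$ of the chosen parity, and indices $\alpha^*=(\mu,p,q)$, such that
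\[
\beta+\alpha^*\cdot\omega=O(1/q).
\]
In particular $|p|$ is comparable to $q$. Put
\[
\varepsilon:=\frac{i^{q+1}}{t\,(|p|!\,q!)^2}\in\R,\qquad J:=\{\beta'\in\R\mid|\beta'+\alpha^*\cdot\omega-\varepsilon|<|\varepsilon|/q\}.
\]
The interval $J$ has length at least $e^{-Cq\log q}$, and its points are at distance $O(1/q)$ from $\beta$.

We claim that for large $q$ there is a good $\beta_q\in J$ with
\begin{equation}\label{eq:others}
|\beta_q+\alpha\cdot\omega|\ge c'e^{-|\alpha|}\quad\text{for all }\alpha\neq\alpha^*,
\end{equation}
where $c'\in(0,1)$ depends only on $\beta$. There are three ranges of $\alpha$.

If $|\alpha|\le q^{1/(r+2)}$, then $|\beta+\alpha\cdot\omega|$ is much larger than $1/q$ because $\beta$ is good. So every $\beta'\in J$ satisfies $|\beta'+\alpha\cdot\omega|\ge\frac12|\beta+\alpha\cdot\omega|$, which suffices.

If $q^{1/(r+2)}<|\alpha|\le q^2$ and $\alpha\ne\alpha^*$, then by \eqref{eq:dioph} every $\beta'\in J$ satisfies
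\[
|\beta'+\alpha\cdot\omega|\ge|(\alpha-\alpha^*)\cdot\omega|-2|\varepsilon|\ge c(2q^2)^{-r}-2|\varepsilon|\ge e^{-|\alpha|}.
\]

Finally, the numbers that violate \eqref{eq:others} for some $|\alpha|>q^2$ form a set of measure $O(e^{-q^2/2})$. This is less than the length of $J$, and the claim follows.

Let $\varepsilon':=\beta_q+\alpha^*\cdot\omega=\varepsilon(1+o(1))$ and $\zeta_q(\tau):=-i\varepsilon'\kappa(\varepsilon',\tau)$. Then \eqref{eq:kappa} gives $|\zeta_q|\le2$ and Part~(2). By \eqref{eq:W}, the term with index $\alpha^*$ in $M_{\beta_q}(\tau)$ is
\[
\zeta_q(\tau)\,\frac{iW_p(1)W_q(i)}{\varepsilon'}\,W_\mu=\zeta_q(\tau)(1+o(1))\,g .
\]
By \eqref{eq:kappa} and \eqref{eq:others}, all other terms of $M_{\beta_q}(\tau)$, and all terms of $M_\beta(\tau)$, are dominated by a constant times $|w_\alpha|e^{|\alpha|}$. This is summable, locally uniformly in $x$. For each fixed $\alpha$ we have $\kappa(\beta_q+\alpha\cdot\omega,\tau)\to\kappa(\beta+\alpha\cdot\omega,\tau)$ uniformly on $[0,\infty]$. Part~(3) follows.
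\end{proof}

\begin{defn}
Let $\mathcal C\subseteq\Hol(\C^m)$ be open and convex. A pair $(\beta,T)$ is \emph{admissible} for $\mathcal C$ if $\beta$ is good and $M_\beta(\tau)\in\mathcal C$ for all $\tau\in[T,\infty]$.
\end{defn}

\begin{lem}\label{lem:steer}
Let $(\beta_0,T)$ be admissible for $\mathcal C$, and let $I$ be an open interval containing $\beta_0$. Then
\[
\Sigma:=\{M_\beta(\infty)\mid\beta\in I,\ (\beta,T)\text{ is admissible for }\mathcal C\}
\]
is dense in $\mathcal C$.
\end{lem}

\begin{proof}
We first show that for every generator $g$,
\begin{equation}\label{eq:move}
f\in\overline\Sigma\ \text{ and }\ \{f+\zeta g\mid|\zeta|\le2\}\subseteq\mathcal C\quad\Longrightarrow\quad f+g\in\overline\Sigma .
\end{equation}
The second hypothesis is open in $f$, so we may assume $f=M_\beta(\infty)$ with $\beta\in I$ and $(\beta,T)$ admissible. For $T'\ge T$ large enough, the compact set
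\[
\{M_\beta(\tau)\mid T\le\tau\le T'\}\cup\{M_\beta(\tau)+\zeta g\mid T'\le\tau\le\infty,\ |\zeta|\le2\}
\]
lies in $\mathcal C$. Take $\beta_q$ from Lemma~\ref{lem:step}. For large $q$, the path $M_{\beta_q}|_{[T,\infty]}$ lies in any prescribed neighbourhood of this set. So $\beta_q\in I$ and $(\beta_q,T)$ is admissible for large $q$, while $M_{\beta_q}(\infty)\to f+g$. This proves \eqref{eq:move}.

Now let $f=M_{\beta_0}(\infty)$ and suppose $f'=f+g_1+\cdots+g_k\in\mathcal C$ with generators $g_j$. Starting from $f$, add $g_1/n,\ldots,g_k/n$ in turn, and repeat this $n$ times. For large $n$, all the discs appearing in \eqref{eq:move} lie in a small neighbourhood of the compact segment $[f,f']\subseteq\mathcal C$. Hence $f'\in\overline\Sigma$. By Lemma~\ref{lem:dense}, such $f'$ are dense in $\mathcal C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:divisors}]
Exhaust $D$ by polynomially convex compact sets $\emptyset=K_0\subseteq K_1\subseteq\cdots$, and put
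\[
\mathcal C_k:=\{f\in\Hol(\C^m)\mid\Re f<-1\text{ on }K_k\}.
\]
These are decreasing open convex sets. Choose points $p_k\in\C^m\setminus D$ such that every tail of the sequence is dense in $\C^m\setminus D$. If $D=\C^m$, omit all conditions involving $p_k$. There is a polynomial $Q$ with $Q(p_k)=1$ and $|Q|<1/4$ on $K_k$. Taking $4Q-2$ shows that the open set $\{f\in\mathcal C_k\mid\Re f(p_k)>1\}$ is non-empty. Let $\lambda_1,\lambda_2,\ldots$ enumerate $\Z\omega_1+\cdots+\Z\omega_r$.

Start with any compact interval $I_0$, a good $\beta_0$ in its interior, and $T_0=1$. Suppose that $(\beta_k,T_k)$ is admissible for $\mathcal C_k$ and that $\beta_k$ is interior to $I_k$. Lemma~\ref{lem:steer} gives $\beta_{k+1}$ interior to $I_k$ such that $(\beta_{k+1},T_k)$ is admissible for $\mathcal C_k$, and such that $M_{\beta_{k+1}}(\infty)$ lies in $\mathcal C_{k+1}$ and has real part greater than $1$ at $p_{k+1}$. For $T_{k+1}>T_k+1$ large enough, $(\beta_{k+1},T_{k+1})$ is then admissible for $\mathcal C_{k+1}$, and the conditions
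\begin{equation}\label{eq:open}
M_\beta([T_k,T_{k+1}])\subseteq\mathcal C_k,\qquad\Re M_\beta(p_{k+1},T_{k+1})>1,\qquad\beta\ne\lambda_{k+1}
\end{equation}
hold for $\beta=\beta_{k+1}$. They involve only a bounded range of $\tau$ and are therefore open in $\beta$. So they hold on a compact interval $I_{k+1}\subseteq I_k$ with $\beta_{k+1}$ in its interior.

Any $\beta\in\bigcap_kI_k$ satisfies \eqref{eq:open} for all $k$, and hence has the required properties. Since $I_0$ was arbitrary, such $\beta$ are dense.
\end{proof}

\section{Geometry of the global basins}\label{sec:geometry}

We now write down the universal family and derive the classification of attracting components.

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
In Section~\ref{subsec:maps} take $r=m+2$, $\omega_j=2^{j/r}$, $m_1=m_2=1$ and
\[
A(x,\theta)=\sum_{j=1}^r\Big(\theta^j-\frac{x^j}{\theta^j}\Big),\qquad H(x,R)=R,
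\]
again with $x^{m+1}:=1$ and $x^{m+2}:=i$. Then $d=4m+10$ and we can take $N=9$. With the abbreviations $\xi^{m+1}:=z^0$ and $\xi^{m+2}:=iz^0$, the last two components of \eqref{eq:V} are the polynomials
\[
V_y=u^8\Big(i\beta-2u+i\sum_{j=1}^r\omega_j\Big(\frac{z^j}{z^0}+\frac{\xi^j}{z^j}\Big)\Big)y+u^{10},\qquad V_v=u^6yv .
\]
The resulting automorphism $F_\beta$ is affine in $\beta$, and its degree is that of $u^{10}$, namely $10m+30$. The coefficients $w_\alpha$ of $A$ are the products $\prod_jW_{\alpha_j}(x^j)$. So the associated mean is \eqref{eq:series}, and $L=\Re M_\beta$. For $\beta$ as in Theorem~\ref{thm:divisors}, both \eqref{eq:nonres} and the hypotheses of Proposition~\ref{prop:basin} hold, and the theorem follows.
\end{proof}

To pass from Runge domains to Stein manifolds we use the following case of a theorem of F.~Forstneri\v c and E.~F.~Wold \cite[Theorem~1.1]{FW}.

\begin{thm}\label{thm:FW}
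Let $X$ be a closed complex submanifold of $\C^n$, where $n\ge2$ and $\dim X<n$. Then the total space of the normal bundle of $X$ is biholomorphic to a Runge domain in $\C^n$.
\end{thm}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
$(1)\Rightarrow(2)$ is trivial.

$(2)\Rightarrow(3)$. Let $K\subseteq\Bas(F)$ be compact. Then $F^n\to0$ uniformly on a closed $\varepsilon$-neighbourhood of $K$, and hence on the polynomial hull of that neighbourhood. This hull contains the $\varepsilon$-neighbourhood of the hull $\widehat K$. So $\widehat K\subseteq\Bas(F)$, and the components of $\Bas(F)$ are Stein (cf.\ \cite{Ue}). The manifold $X$ is a closed submanifold of such a component and has trivial normal bundle in it. Hence $X$ is Stein and $TX$ is stably trivial.

$(3)\Rightarrow(1)$. Embed $X$ properly in some $\C^n$, with normal bundle $\nu$. As $X$ is Stein, $TX\oplus\nu$ is trivial. As $TX$ is stably trivial, $\nu\oplus\Hol^k$ is trivial for some $k\ge2$. This is the normal bundle of $X$ in $\C^{n+k}$. By Theorem~\ref{thm:FW}, the product $X\times\C^{n+k-\dim X}$ is biholomorphic to a Runge domain $D$, and Theorem~\ref{thm:universal} applies.
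\end{proof}

\begin{proof}[Proof of Remark~\ref{rem:kob}]
Let $F$ be a polynomial automorphism with $\Bas(F)\neq\emptyset$. Its Jacobian is constant, and has modulus less than $1$ because volumes shrink in the basin. So the spectral subspace $E^s$ of $dF_0$ for the eigenvalues in $\mathbb D$ is non-zero. Let $E'$ be the complementary spectral subspace, and fix $c<1$ larger than the moduli of those eigenvalues.

The strong stable manifold theorem gives balls $U\subseteq\C^d$ and $U^s\subseteq E^s$ around $0$ with two properties. First, two forward orbits in $2U$ coincide if their distance is $O(c^n)$ and their initial points differ by an element of $E'$. Second, if the forward orbit of $q$ stays in $U$ and $s\in U^s$, then there is a point $\gamma(q,s)\in q+s+E'$ whose orbit stays in $2U$ at distance $O(c^n)$ from that of $q$. The estimate is uniform, and $\gamma$ is holomorphic when $q$ ranges over an open set of such points.

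Let $p\in\Bas(F)$. After applying an iterate, we may assume that $p$ has a neighbourhood $U_0$ whose forward images lie in $U$ and shrink to $0$. For fixed $s$, the map $\gamma(\cdot,s)$ is injective on $F^n(U_0)$ by the first property. Its image is therefore an open set on which the iterates tend to $0$ uniformly. So $\gamma(F^n(p),\cdot)$ maps $U^s$ into $\Bas(F)$ for every $n$. For large $n$ we have $F^n(\gamma(p,s))=\gamma(F^n(p),s_n)$ with $s_n\to0$. Since $F$ is an automorphism of $\Bas(F)$, the Kobayashi pseudodistance between $p$ and $\gamma(p,s)$ vanishes.
\end{proof}

\section{The number of attracting components}\label{sec:number}

In this section we prove Theorem~\ref{thm:dioph} and Corollary~\ref{cor:undec}. We use a single frequency and a rational $\beta$, so there are no small divisors and the means converge to an elementary function.

Take $r=1$, $\omega=1$ and $\beta=\delta=1/2$. Then \eqref{eq:dioph} and \eqref{eq:nonres} hold. The next identity is a special case of a sum rule for Bessel functions \cite{Ne}.

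\begin{lem}\label{lem:sine}
For $x\in\C$, the mean associated with $A=\theta-x^2/(16\theta)$ converges locally uniformly to $2i\,(\sin x)/x$ as $\tau\to\infty$.
\end{lem}

\begin{proof}
By \eqref{eq:kappa}, the limit is $\sum_niW_n(x^2/16)/(n+\frac12)$. We have $i/(n+\frac12)=\int_0^\pi e^{i\phi}e^{2in\phi}\,d\phi$. By \eqref{eq:gen} and the symmetry $\phi\mapsto\pi-\phi$, the limit equals
\[
i\sum_{k\ge0}\frac{(-x^2/4)^k}{(k!)^2}\int_0^\pi\sin^{2k+1}\phi\,d\phi=2i\sum_{k\ge0}\frac{(-x^2)^k}{(2k+1)!}.\qedhere
\]
\end{proof}

Let $P\in\Z[t_1,\ldots,t_k]$ have degree at most $e$, where $e\ge1$. For $x=(x^0,\ldots,x^k)\in\C^{k+1}$ and a positive integer $C$, define the polynomials
\[
Q(x):=(x^0)^eP(x^1/x^0,\ldots,x^k/x^0),\qquad\Theta(x):=C(x^0+\cdots+x^k)^e .
\]
Let $\square:=\{w\in\C\mid|\Re w|<1,\ |\Im w|<1\}$, and let $D_P\subseteq\C^{k+1}$ be the open set given by
\begin{equation}\label{eq:DP}
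\Re x^0<4,\qquad2Q(x)\in\square,\qquad\Re x^j>2\ \text{ and }\ \Theta(x)\sin x^j\in\square\quad\text{for }0\le j\le k .
\end{equation}

\begin{lem}\label{lem:DP}
One can compute $C$ from $P$ so that the components of $D_P$ are in bijection with the solutions of $P=0$ in positive integers, and each of them is biholomorphic to $\mathbb D^{k+1}$.
\end{lem}

\begin{proof}
Let $n=(1,n_1,\ldots,n_k)$ be a vector of positive integers, with $n_0=1$. Write $x=\pi n+w/\Theta(\pi n)$. For $\|w\|_\infty<5$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\Theta(x)\sin x^j=(-1)^{n_j}w^j+O(1/C),\qquad Q(x)=\pi^eP(n_1,\ldots,n_k)+O(1/C).
\end{equation}
The implied constants do not depend on $n$, because near $\pi n$ the gradients of $\log\Theta$ and $Q$ are $O(1)$ and $O(\Theta(\pi n)/C)$ respectively. They can be bounded explicitly in terms of $k$, $e$ and the coefficients of $P$. We take $C$ large compared with these bounds.

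The polydiscs $U_n:=\{\|w\|_\infty<4\}$ are pairwise disjoint, and we claim that they cover $D_P$. Let $x\in D_P$. Then $|\Theta(x)|\ge C$. From $|\sin(a+ib)|^2=\sin^2a+\sinh^2b$ we see that the distance from $x^j$ to $\pi\Z$ is at most $\frac\pi2|\sin x^j|<3/|\Theta(x)|$. The conditions on the real parts force the nearest point of $\pi\Z^{k+1}$ to be $\pi n$ with $n$ as above. Moreover $\Theta(x)/\Theta(\pi n)=1+O(1/C)$, so $x\in U_n$.

On $U_n$ the conditions on the real parts hold automatically. By \eqref{eq:taylor}, the condition $2Q\in\square$ holds everywhere on $U_n$ if $P(n_1,\ldots,n_k)=0$, and nowhere on $U_n$ otherwise. By \eqref{eq:taylor} and Cauchy's estimate, the map $w\mapsto(\Theta\sin x^j)_j$ is $C^1$-close on $U_n$ to a linear isometry. So it is injective, and its image contains $\square^{k+1}$. Therefore $D_P\cap U_n$ is biholomorphic to $\square^{k+1}\cong\mathbb D^{k+1}$ in the first case and empty in the second.
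\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dioph}]
The conditions \eqref{eq:DP} amount to $5k+10$ inequalities $\Re G^l(x)<0$. Each $G^l$ is an affine expression in $\sin x^0,\ldots,\sin x^k$ with coefficients in $\Q(i)[x]$, and is either non-constant or equal to $-1$. In Section~\ref{subsec:maps} take $m=m_1=k+1$ and $m_2=5k+10$, and put
\[
A^j(x,\theta)=\theta-\frac{(x^j)^2}{16\theta}\quad\text{for }0\le j\le k .
\]
Let $H^l$ be obtained from $G^l$ by replacing $\sin x^j$ with $x^jR^j/(2i)$. The resulting automorphism $F$ has coefficients in $\Q(i)$, can be computed from $P$, and acts in dimension $d=14k+28$.

By Lemma~\ref{lem:sine}, $L(x,\tau)\to\max_l\Re G^l(x)$ locally uniformly. This gives Condition~(a) of Proposition~\ref{prop:basin} for $D=D_P$. Condition~(b) follows because non-constant holomorphic functions are open. Hence $\Bas(F)\cong D_P\times\C^*\times\C^{13k+26}$, and Lemma~\ref{lem:DP} concludes the proof.
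\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:undec}]
By the nine unknowns theorem of Yu.~Matiyasevich (see \cite{Jo}), there is an integer polynomial $P(a,t_1,\ldots,t_9)$ such that the set of $a\in\N$ for which $P(a,\cdot)$ has a zero in positive integers is not recursive. Apply Theorem~\ref{thm:dioph} to $P(a,\cdot)$. Then $d=154$, and $N$ and the degree of $V$ can be bounded in terms of $\deg P$. This proves the first case.

For the second case take $f=\id+V$ on $\C^{77}$, with the same $V$. It suffices to show that $\Bas(f)\ne\emptyset$ if and only if $D_P\neq\emptyset$. The orbits of $f$ satisfy the recurrences \eqref{eq:rec} with $\delta=0$, for which Lemma~\ref{lem:rec} holds from time $n_0$ on with $E_n=\prod_{k=n_0}^{n-1}(1+a_k)$. Now $u$ evolves by the one-dimensional map
\[
u\mapsto u\prod_j(1+a^j(u))=u(1-u^N+O(u^{2N-2})).
\]
Let $\Pi'\subseteq\C^{77}$ be the set where $u$ lies in a small attracting petal of this map around the positive real axis. On $\Pi'$ we have \eqref{eq:un} and \eqref{eq:zn}, and $x$ is constant along orbits. So the estimates leading to \eqref{eq:growth} apply unchanged. They show that $\Pi'\cap\{x\in D_P\}\subseteq\Bas(f)$, which proves one implication.

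Conversely, suppose $\Bas(f)\neq\emptyset$. Since $f$ is dominant, Baire's theorem gives a point of $\Bas(f)$ at which all iterates are locally biholomorphic and $u_n\ne0$ for all $n$. By the Leau--Fatou theorem, $\tau_nu_n$ tends to an $N$-th root of unity, and this root is $1$ as in Step~4 of the proof of Proposition~\ref{prop:base}. So a late point of the orbit has a neighbourhood in $\Pi'\cap\Bas(f)$ on which we may take $n_0=0$ in all the recurrences. There $v_n^l=E_n^lv_0^l$, and the last part of the proof of Proposition~\ref{prop:basin} shows that $x\in D_P$.
\end{proof}

\end{document}
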